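\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\HH{{\mathcal H}}
\def\OO{{\mathcal O}}
\def\Rt{{\widetilde R}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\KZ}{KZ}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Cellular bases for the Hecke algebras\\ of complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\HH(W)$ be the generic Hecke algebra of a complex reflection group $W$. Ordering the irreducible characters of $W$ by a $c$-function gives a chain of ideals of $\HH(W)$. We prove that these ideals and the corresponding quotients are free over the ring of definition $\Z[\mathbf u^{\pm1}]$. We deduce that, over a splitting ring in which the bad primes are invertible, $\HH(W)$ has a basis with the multiplicative properties of a cellular basis. It is cellular in the sense of Graham and Lehrer for every irreducible $W$ other than $G_{27}$, $G_{29}$, $G_{34}$ and $G(de,e,n)$ with $\gcd(e,n)>2$. For these groups the involution is twisted by a permutation of the characters. Some such exception is unavoidable: we show that the generic Hecke algebra of $G(3,3,3)$ is not cellular.
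\end{abstract}

\maketitle

\section{Introduction}

Much of the representation theory of the Iwahori--Hecke algebra of a finite Coxeter group rests on three facts: the algebra is free over its ring of definition, it is symmetric, and it is cellular once the bad primes are inverted. The last fact provides Specht modules, a classification of the simple modules and unitriangular decomposition matrices, for all values of the parameters at once.

Brou\'e, Malle and Rouquier \cite{BMR} attached a generic Hecke algebra $\HH(W)$ to every complex reflection group $W$. It is defined over a Laurent polynomial ring $R=\Z[\mathbf u^{\pm1}]$. The analogues of the first two facts are the freeness conjecture of \cite{BMR} and the symmetrising trace conjecture of \cite{BMM}. Chavli and Chlouveraki \cite{CC} give an account of both, and prove their parabolic versions for several groups of rank $2$ by constructing bases adapted to a subalgebra. The freeness conjecture is a theorem, and the trace conjecture has just been proved in \cite{CCPP}. This paper deals with the third fact, which asks for a basis adapted to a chain of ideals.

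Consider an algebra with a basis $(C^\chi_{ab})$, where $\chi$ runs over a poset. Following Du and Rui \cite{DR}, we call the basis \emph{standard} if, for every element $h$ of the algebra,
\begin{equation}\label{standard}
hC^\chi_{ab}\equiv\sum_{a'}x^\chi_{a'a}(h)\,C^\chi_{a'b}
\qquad\text{and}\qquad
C^\chi_{ab}h\equiv\sum_{b'}y^\chi_{bb'}(h)\,C^\chi_{ab'} .
\end{equation}
Here the congruences are modulo the span of the $C^\psi_{a'b'}$ with $\psi>\chi$, and the coefficients depend only on the indices shown. The basis is \emph{cellular} \cite{GL} if, moreover, $C^\chi_{ab}\mapsto C^\chi_{ba}$ is an anti-automorphism.

\medskip\noindent
\textbf{The cellularity problem.} \emph{Is $\HH(W)$ cellular over a splitting ring in which the bad primes are invertible?}
\medskip

Graham and Lehrer \cite{GL} proved cellularity for $G(d,1,n)$. Geck \cite{Ge07,Ge09} proved it for real reflection groups, using Lusztig's properties P1--P15 of the Kazhdan--Lusztig basis. For $G(de,e,n)$ over a field, Hu, Mathas and Rostam \cite{HMR} obtained a variant, skew cellularity, in which the involution may permute the poset. For arbitrary $W$, Bellamy and Thiel \cite{BT} showed that the specialisations of $\HH(W)$ to $\C$ have standard bases. Their proof uses the category $\mathcal O$ of the rational Cherednik algebra \cite{GGOR}, whose relation to cell modules is studied in \cite{CGG}. It gives no information in positive characteristic.

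A choice $\gamma$ of real weights for the parameters attaches a number $c_\chi(\gamma)$ to each $\chi\in\Irr(W)$, see \S\ref{ideals}. For $r\in\R$, let $I_r\subset\HH(W)$ be the annihilator of the generic irreducible representations with $c_\chi(\gamma)<r$. We call the $I_r$ the \emph{cell ideals}. Our first result requires no extension of scalars.

\begin{thm}\label{A}
For every complex reflection group $W$, every $\gamma$ and every $r$, the $R$-modules $I_r$ and $\HH(W)/I_r$ are free.
\end{thm}

Now let $\Rt$ be obtained from $R$ by adjoining suitable roots of the parameters and the integers of a sufficiently large number field, and by inverting the bad primes (see \S\ref{hecke}). All bad primes divide $|W|$.

\begin{thm}\label{B}
Let $W$ be any complex reflection group and let $\gamma$ be generic. Order $\Irr(W)$ by setting $\psi>\chi$ if $c_\psi(\gamma)>c_\chi(\gamma)$. Then $\Rt\otimes_R\HH(W)$ has a standard basis
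$$\{C^\chi_{ab}\mid \chi\in\Irr(W),\ 1\le a,b\le\chi(1)\}.$$
It can be chosen so that $(C^\chi_{ab})^*\equiv\pm C^{\chi^*}_{ba}$, where $*$ is induced by an anti-involution of the braid group, $\chi\mapsto\chi^*$ is the resulting involution of $\Irr(W)$, and the sign depends only on $\chi$.
\end{thm}

By \cite{DR}, it follows that every specialisation of $\Rt\otimes_R\HH(W)$ to a field is split, that its simple modules are the heads of certain cell modules, and that its decomposition matrix is unitriangular. The answer to the cellularity problem itself depends on the group.

\begin{thm}\label{C}
Let $W$ be an irreducible complex reflection group.
\begin{itemize}
\item[(a)] If $W$ is not $G_{27}$, $G_{29}$, $G_{34}$, or $G(de,e,n)$ with $\gcd(e,n)>2$, then the basis of Theorem \ref{B} can be chosen to be cellular.
\item[(b)] If $W=G(e,e,3)$ with $3\mid e$, then $\Rt\otimes_R\HH(W)$ is not cellular, for any choice of involution.
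\end{itemize}
\end{thm}

For the other groups excluded in (a), we do not decide whether some other involution makes the algebra cellular, and we do not determine the signs in Theorem \ref{B}.

The main difficulty lies in Theorem \ref{A}. The ideals $I_r$ are saturated, but a saturated submodule need not be a direct summand, as the line spanned by $(p,q-1)$ in $\Z[q^{\pm1}]^2$ shows. We have to exclude this behaviour at the points where the characteristic is positive and the parameters are roots of unity. To do so, we identify $\HH(W)$ with the solution space of a differential equation on $\C^\times$. Near $\infty$ the solutions are filtered by subspaces spanned by braids, and near $0$ they are filtered by the cell ideals. Shifting the parameter of the equation by large integers produces a family of flags which interpolates between the two ends. We measure the $p$-adic size of these flags by a subharmonic function, and Liouville's theorem carries integrality from $\infty$ to $0$.

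Several ingredients have known antecedents. The solutions of \S\ref{infinity} are of the kind studied for real groups by R\"osler and de Jeu \cite{RdJ}. The filtration of \S\ref{origin} is an analytic form of the standard filtration of the projective object representing the KZ functor \cite{GGOR}. Shift operators for these equations go back to Opdam; see \cite{BC,EV}. Flags defined by exponential growth, and their jumps across walls, are familiar from WKB analysis \cite{GMN}. The classification of complex reflection groups enters only through Theorem \ref{known} and the group-theoretic facts quoted in \S\ref{involution}.

\section{Hecke algebras and cell ideals}

This section fixes the notation and recalls the known results that we need.

\subsection{Hecke algebras}\label{hecke}
Let $W\subset \mathrm{GL}(V)$ be a non-trivial complex reflection group. We may assume that $V^W=0$. Let $\mathcal A$ be the set of reflecting hyperplanes and $\mathcal M$ their complement. For $H\in\mathcal A$, let $\alpha_H$ be a linear form with kernel $H$, let $W_H$ be the pointwise stabiliser of $H$, and put $e_H=|W_H|$ and $\zeta_H=\exp(2\pi i/e_H)$.

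The braid group is $B(W)=\pi_1(\mathcal M/W)$, with base point the image of some $x_0\in\mathcal M$. A \emph{braided reflection} around $H$ is a generator of the monodromy around $H$ lifting the element of $W_H$ of determinant $\zeta_H$. We write $\boldsymbol\pi$ for the central element given by the loop $t\mapsto e^{2\pi it}x_0$.

Take indeterminates $u_{H,j}$, for $0\le j<e_H$, depending only on $j$ and the orbit of $H$, and put $R=\Z[\mathbf u^{\pm1}]$. The algebra $\HH=\HH(W)$ is the quotient of $R[B(W)]$ by the relations $\prod_j(s-u_{H,j})=0$, where $s$ is any braided reflection around any $H$.

\begin{thm}\label{known}
The $R$-module $\HH$ is free of rank $|W|$. There are a number field $K$ and an integer $m\geq 1$ such that, if $u_{H,j}=\zeta_H^jv_{H,j}^m$, then $K(\mathbf v)\otimes_R\HH$ is split semisimple. Its simple modules $V_\chi$ correspond to the characters $\chi\in\Irr(W)$ under the specialisation $v_{H,j}\mapsto1$.
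\end{thm}

References for the first statement are collected in \cite[\S3.1]{CC}, and the rest is due to Malle \cite{Mal}. A prime $p$ is \emph{bad} if $\HH$ is not semisimple over an algebraic closure of $\F_p(\mathbf u)$. Separability is an open condition and $\HH$ specialises to the group algebra, so bad primes divide $|W|$. We put
$$\Rt=\Z_K[1/p: p\text{ bad}][\mathbf v^{\pm1}],$$
where $\Z_K$ is the ring of integers of $K$. We allow ourselves to enlarge $K$ finitely many times.

\subsection{Cell ideals}\label{ideals}
Let $\varepsilon_{H,j}=e_H^{-1}\sum_{w\in W_H}\det(w)^{-j}w$. For a family $k=(k_{H,j})$ of complex numbers, indexed like $\mathbf u$, put
$$z_H(k)=e_H\sum_jk_{H,j}\varepsilon_{H,j},\qquad Z(k)=\sum_{H\in\mathcal A}z_H(k).$$
The element $Z(k)$ is central in $\C W$. It acts on the simple module $E_\chi$ with character $\chi$ by a scalar $c_\chi(k)$. The coefficients of the linear form $c_\chi$ are both rational numbers and algebraic integers, so they lie in $\Z$. We call $k$ \emph{normalised} if $\sum_jk_{H,j}=0$ for all $H$, that is, if the coefficient of $1$ in each $z_H(k)$ vanishes.

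Fix a real family $\gamma=(\gamma_{H,j})$. The cell ideals are
$$I_r=\{h\in\HH\mid hV_\chi=0\text{ whenever }c_\chi(\gamma)<r\},\qquad I_{>r}=\bigcup_{r'>r}I_{r'}.$$
The form $c_\chi$ depends only on the multiplicities of the eigenvalues of the braided reflections on $V_\chi$. It is therefore unchanged by Galois conjugation over $\Q(\mathbf u)$, and $K(\mathbf v)\otimes I_r$ is the sum of the blocks $\End(V_\chi)$ with $c_\chi(\gamma)\ge r$.

We call $\gamma$ \emph{generic} if $c_\chi(\gamma)=c_\psi(\gamma)$ implies $c_\chi=c_\psi$. By perturbing and rescaling $\gamma$, we see that every cell ideal is a cell ideal for some generic integral weight. \emph{From now on, $\gamma$ is generic and integral.}

\subsection{Monodromy representations}
Let $\HH_k$ be the specialisation of $\HH$ at $v_{H,j}=\exp(-2\pi ik_{H,j}/m)$. For a $\C W$-module $E$, consider the system
\begin{equation}\label{kz}
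dy=\sum_{H\in\mathcal A}\frac{d\alpha_H}{\alpha_H}\,z_H(k)\,y
\end{equation}
for $E$-valued functions on $\mathcal M$. It is integrable, and invariant under the action $(wy)(x)=w\,y(w^{-1}x)$. A braid given by a path from $x_0$ to $wx_0$ acts on the solutions near $x_0$: it sends $y$ to the continuation of $wy$ back along the path. This makes the solution space an $\HH_k$-module $\KZ_k(E)$ \cite[\S4]{BMR}.

The family $\KZ_k(E_\chi)$ is holomorphic in $k$ and equals $E_\chi$ at $k=0$. Over the field of meromorphic functions of $k$, it is thus isomorphic to $V_\chi$. The element $\boldsymbol\pi^{-1}$ acts on it by $\exp(2\pi ic_\chi(k))$.

\section{The regular representation as a monodromy representation}

In this section we realise $\HH_k$ itself as a space of solutions, and we describe these solutions near infinity and near the origin.

Fix $\lambda\in V^*$ with trivial stabiliser. For $x\in V$, let $\Lambda(x)$ be the diagonal endomorphism $w\mapsto\langle w\lambda,x\rangle w$ of $\C W$. Consider the system
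\begin{equation}\label{dunkl}
dy=\Big(d\Lambda+\sum_{H\in\mathcal A}\frac{d\alpha_H}{\alpha_H}\,z_H(k)\Big)y
\end{equation}
for $\C W$-valued functions, where $\C W$ acts by left multiplication. It is $W$-invariant. It is integrable because \eqref{kz} is, and because $[\Lambda(x),z_H(k)]$ is $\alpha_H(x)$ times a constant matrix. Its residues are those of \eqref{kz}, so its monodromy satisfies the Hecke relations for non-resonant $k$, and by continuity for all $k$. Hence its solution space $\Sol_k$ is an $\HH_k$-module of dimension $|W|$.

Put
$$\mathcal D=\{x\in V\mid\re\langle\lambda,x\rangle<\re\langle w\lambda,x\rangle\text{ for all }w\ne1\}.$$
This open convex cone is contained in $\mathcal M$, and it is non-empty because $W\lambda$ lies on a sphere. We choose $x_0\in\mathcal D$ so that the numbers $a_w=\langle w\lambda,x_0\rangle$ are distinct.

\subsection{Solutions near infinity}\label{infinity}

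\begin{lem}\label{bounded}
Consider the equation $y'=(D+B(\sigma))y$ for large real $\sigma$. Assume that $D$ is constant and diagonal, with $D_{11}=0$ and $\re D_{jj}\ge\epsilon>0$ for $j\ne1$, and that $B_{11}=0$ and $|B(\sigma)|\le c/\sigma$. Then the bounded solutions form a line, spanned by a solution $e_1+O(1/\sigma)$. The estimate depends only on $c$ and $\epsilon$, and the solution depends holomorphically on parameters.
\end{lem}

\begin{proof}
Write $y=(y_1,y_\perp)$. A bounded solution satisfies
$$y_\perp(\sigma)=-\int_\sigma^\infty e^{(\sigma-\sigma')D}(By)_\perp\,d\sigma'=O(1/\sigma),\qquad y_1(\sigma)=y_1(\infty)-\int_\sigma^\infty(By_\perp)_1\,d\sigma'.$$
On a half-line sufficiently far out, the right-hand sides define a contraction for the norm $\sup(|y_1|+\sigma^{1/2}|y_\perp|)$.
\end{proof}

\begin{prop}\label{regular}
There is $f_k\in\Sol_k$, holomorphic in $k$, such that $h\mapsto hf_k$ is an isomorphism $\HH_k\to\Sol_k$ for every $k$. For each $\vartheta\in\R$ there is an $R$-basis $(b_w)_{w\in W}$ of $\HH$ such that, for every normalised $k$,
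\begin{equation}\label{ray}
(b_wf_k)(sx_0)=e^{a_ws}(w+o(1))\qquad\text{as }s\to\infty\text{ with }\arg s=\vartheta.
\end{equation}
\end{prop}

\begin{proof}
Suppose first that $k$ is normalised. Applying Lemma \ref{bounded} along the rays $\sigma\mapsto\sigma x$ of $\mathcal D$, we obtain a holomorphic function
$$f_k(x)=e^{\langle\lambda,x\rangle}(1+O(1/|x|))$$
on $\mathcal D$ which solves \eqref{dunkl} in the radial direction. The estimate is uniform on closed subcones. Let $\nabla$ be the connection defined by \eqref{dunkl}, and let $\xi\in V$. By integrability, $\sigma\mapsto\sigma(\nabla_\xi f_k)(\sigma x)$ is again a radial solution. Divide it by $e^{\sigma\langle\lambda,x\rangle}$. By Cauchy's estimates, the result is bounded and its coefficient of $1\in W$ is $O(1/\sigma)$. So it vanishes by Lemma \ref{bounded}, and $f_k\in\Sol_k$.

Put $x=e^{i\vartheta}x_0$. Given $w$, choose $\xi\in w\mathcal D$ with $\alpha_H(\xi)/\alpha_H(x)\notin\R$ for all $H$. The half-line $x+\R_{\ge0}\xi$ lies in $\mathcal M$ and eventually stays in $w\mathcal D$. Continue $wf_k$ from $w\mathcal D$ back along this half-line to $x$, and then along the circular arc to $x_0$. The result is $b_wf_k$, where $b_w$ is the image of a braid which lifts $w$ and does not depend on $k$.

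For $\rho>0$, consider the half-line $\sigma\mapsto\rho x+(\sigma-\rho)\xi$, with $\sigma\ge\rho$. On it, $|\alpha_H|\ge c\sigma$ for a constant $c>0$ independent of $\rho$, and $e^{-\langle w\lambda,\cdot\rangle}b_wf_k$ tends to $w$. By Lemma \ref{bounded}, the value of this function at $\sigma=\rho$ is $w+O(1/\rho)$. This proves \eqref{ray}, and shows that the $b_wf_k$ form a basis of $\Sol_k$.

An arbitrary $k$ is obtained from a normalised one by multiplying the solutions by $\prod_H\alpha_H^{\sum_jk_{H,j}}$. This multiplies the action of each braid by a non-zero scalar. So we obtain $f_k$ for all $k$, and the $b_wf_k$ always form a basis. Since $\dim\HH_k=|W|$, the map $h\mapsto hf_k$ is bijective.

The determinant of $(b_w)$ with respect to an $R$-basis of $\HH$ has no zero on the complex torus, so it is an integer times a monomial. At $u_{H,j}=\zeta_H^j$ it becomes a unit in a ring of cyclotomic integers, because $b_w$ specialises to $w$. Hence the integer is $\pm1$.
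\end{proof}

\subsection{Solutions near the origin}\label{origin}
Every complex value of $\mathbf v$ comes from a parameter $k$ such that
\begin{equation}\label{deep}
\re c_\chi(k)>\re c_\psi(k)\quad\text{whenever}\quad c_\chi(\gamma)>c_\psi(\gamma),
\end{equation}
since we may add to $k$ a large multiple of $m\gamma$. Let $\OO_k$ be the ring of germs of holomorphic functions at such a $k$. It is faithfully flat over the corresponding local ring of $\C[\mathbf v^{\pm1}]$.

\begin{prop}\label{complex}
The submodule $\OO_k\otimes I_r$ is a direct summand of $\OO_k\otimes\HH$ over $\OO_k$. As left modules over $\OO_k\otimes\HH$,
$$\OO_k\otimes(I_r/I_{>r})\cong\bigoplus_{c_\chi(\gamma)=r}\KZ(E_\chi)^{\oplus\chi(1)},$$
where $\KZ(E_\chi)$ denotes the germ at $k$ of the family of monodromy representations.
\end{prop}

\begin{proof}
On the segment $s\mapsto sx_0$, the system reads $sy'=(Z(k)+s\Lambda(x_0))y$. By \eqref{deep}, the distinct eigenvalues of $Z(k)$ have real parts which stay apart near $k$. Levinson's theorem \cite[Ch.~3, Theorem 8.1]{CL}, in the variable $-\log s$, gives a fundamental matrix $(1+o(1))s^{Z(k)}$ as $s\to0^+$. It is obtained by a uniformly convergent iteration, so it is holomorphic in the parameter.

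The columns belonging to the isotypic components with $c_\chi(\gamma)\ge r$ span a direct summand $F_r$, which is characterised by the growth of its elements as $s\to0^+$. Taking leading coefficients identifies $F_r/F_{>r}$ with the sum of the isotypic components of $\C W$ with $c_\chi(\gamma)=r$.

On the values of solutions at $sx_0$, a braid acts by its monodromy matrix for the system \eqref{dunkl} with $\lambda$ replaced by $s\lambda$. As $s\to0$, this tends to its monodromy matrix for \eqref{kz}. Hence $F_r$ is a submodule and $F_r/F_{>r}$ is as stated. Under the isomorphism of Proposition \ref{regular}, the modules $F_r$ and $\OO_k\otimes I_r$ are saturated and span the same isotypic components over the fraction field. They are therefore equal.
\end{proof}

\section{An integrality theorem for differential equations}

This section contains the step from characteristic zero to positive characteristic. It does not involve reflection groups.

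\subsection{The statement}
Let $\Lambda=\diag(a_1,\dots,a_N)$ have distinct entries and trace zero. Let $Z$ be a Hermitian matrix with zero diagonal and integer eigenvalues. For $\kappa\in\C$, consider the equation
\begin{equation}\label{ode}
s\,\frac{dY}{ds}=(s\Lambda+\kappa Z)Y
\end{equation}
on the universal cover of $\C^\times$. Let $O\subset\C$ be the localisation of the ring of integers of a number field at a non-zero prime $\mathfrak p$. Let $M$ be a free $O[q^{\pm1}]$-module of rank $N$, with an automorphism $T$.

We assume that we are given isomorphisms $Y_\kappa$, holomorphic in $\kappa$, from the specialisation of $M$ at $q=e^{2\pi i\kappa}$ to the solution space of \eqref{ode}, with the following properties:
\begin{itemize}
\item[(i)] $T$ corresponds to the monodromy around $0$;
\item[(ii)] for each $\vartheta\in\R$ there is a basis $(b_j)$ of $M$ such that, for all $\kappa$, we have $Y_\kappa(b_j)(s)=e^{a_js}(e_j+o(1))$ as $s\to\infty$ with $\arg s=\vartheta$.
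\end{itemize}

For real irrational $\kappa$, there is a fundamental matrix $(1+O(s))s^{\kappa Z}$ whose first factor is holomorphic at $0$. So $T$ is diagonalisable over the fraction field, with eigenvalues $q^c$, where $c$ runs over the eigenvalues of $Z$. Let $\Pi^+_r$ be the Pl\"ucker vector of the sum of the eigenspaces with $c\ge r$, and $\Pi^-_r$ that of the sum with $c<r$. We scale these elements of $\bigwedge M$ so that their coordinates are coprime in the factorial ring $O[q^{\pm1}]$.

\begin{thm}\label{integrality}
The vectors $\Pi_r^+$ and $\Pi_r^-$ are non-zero modulo every maximal ideal of $O[q^{\pm1}]$.
\end{thm}

The proof occupies the rest of the section. We extend $Y_\kappa$ to exterior powers. For $J\subset\{1,\dots,N\}$, a subscript $J$ denotes a wedge product of vectors, or a sum of exponents, over $j\in J$. We identify $\bigwedge^N\C^N$ with $\C$. We also identify $\bigwedge^NM$ with $O[q^{\pm1}]$ by means of a basis as in (ii), whose Wronskian is identically $1$.

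\subsection{The shift operator}
Regard $Y_\kappa(s)$ as a map to $\C^N$, and put $P(\kappa,s)=Y_{\kappa+1}(s)Y_\kappa(s)^{-1}$. By (i), this matrix is single-valued in $s$. It has at most exponential growth at $\infty$, and by (ii) it tends to $1$ along every ray. The Phragm\'en--Lindel\"of principle shows that it is holomorphic at $\infty$, so that
$$P(\kappa,s)=1+\sum_{l\ge1}P_l(\kappa)s^{-l}.$$

Equation \eqref{ode} has a unique formal solution $F(\kappa,s)e^{s\Lambda}$ with $F=1+\sum_{l\ge1}F_ls^{-l}$. Indeed, the relations $[\Lambda,F_{l+1}]=-(l+\kappa Z)F_l$ determine the $F_l$ as polynomials in $\kappa$. By uniqueness, $P(\kappa,s)=F(\kappa+1,s)F(\kappa,s)^{-1}$, so each $P_l$ is a polynomial. For real irrational $\kappa$, property (i) gives $P=(1+O(s))s^ZL(1+O(s))$ near $0$, with $L$ a constant matrix commuting with $Z$. The order of the pole at $0$ is thus bounded independently of $\kappa$, and only finitely many $P_l$ are non-zero.

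The substitution $s=\kappa t$ turns \eqref{ode} into
\begin{equation}\label{scaled}
y'=\kappa\,\theta(t)\,y,\qquad\theta(t)=\Lambda+Z/t.
\end{equation}
Let $U\subset\C^\times$ be the cofinite set on which $\theta(t)$ has distinct eigenvalues. Since $Z$ has zero diagonal, the eigenvalues near $\infty$ are the derivatives of functions $\phi_j(t)=a_jt+O(1/t)$.

Equation \eqref{scaled} has unique formal solutions $e^{\kappa\phi_j}\sum_{l\ge0}g_{j,l}(t)\kappa^{-l}$ such that the $g_{j,l}$ are holomorphic at $\infty$ and $g_{j,l}(\infty)=\delta_{l0}e_j$. To see this, note that the equations to be solved are
\begin{equation}\label{wkb}
(\theta-\phi_j')g_{j,0}=0,\qquad(\theta-\phi_j')g_{j,l+1}=g_{j,l}'.
\end{equation}
The component of $g_{j,l}$ in the $j$-th eigenline is determined by the condition that $g'_{j,l}$ have no component in that line. This amounts to integrating a function which is $O(t^{-2})$. The other components are found by inverting $\theta-\phi_j'$.

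All these functions continue analytically to the universal cover $\widetilde U$ of $U$. Put $g_j=g_{j,0}$ and $\phi=\diag(\phi_j)$, and let $G(t,\kappa)$ be the matrix with columns $\sum_lg_{j,l}\kappa^{-l}$. As $\theta$ has trace zero,
\begin{equation}\label{det}
\textstyle\sum_j\phi_j=0,\qquad\det(g_1,\dots,g_N)=1.
\end{equation}

\begin{lem}\label{shift}
The matrix $P(\kappa,\kappa t)$ is a polynomial in $1/\kappa$ and $1/t$. With $t_1=\kappa t/(\kappa+1)$, we have the following identity of power series in $1/\kappa$ with coefficients holomorphic on $\widetilde U$:
\begin{equation}\label{formal}
P(\kappa,\kappa t)\,G(t,\kappa)=G(t_1,\kappa+1)\exp\big((\kappa+1)\phi(t_1)-\kappa\phi(t)\big).
\end{equation}
Moreover, $e^{\phi_j}$ depends only on the point $t\in U$ and on the eigenvalue $\phi'_j(t)$.
\end{lem}

\begin{proof}
Uniqueness of the formal solution over the field $\C((1/\kappa))$ gives
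$$F(\kappa,s)=G(s/\kappa,\kappa)\exp(\kappa\phi(s/\kappa)-s\Lambda).$$
This yields \eqref{formal} as an identity of expansions at $t=\infty$. In the exponent the linear terms cancel, and a term $t^{-l}$ of $\phi$ contributes $t^{-l}\kappa((1+1/\kappa)^{l+1}-1)$. So $P(\kappa,\kappa t)$ involves no positive power of $\kappa$, which proves the first claim.

The identities between the coefficients of the powers of $1/\kappa$ persist under analytic continuation. The constant term says that $g_j$ is an eigenvector of the single-valued matrix $\lim_{\kappa\to\infty}P(\kappa,\kappa t)$, with eigenvalue $\exp(\phi_j-t\phi'_j)$. The last claim follows.
\end{proof}

\subsection{Asymptotic bases}
In Theorem \ref{integrality}, we need only consider a maximal ideal $\mathfrak m$ containing $\mathfrak p$, since the others have height one. Choose a real number $\kappa_0$ such that $q_0=e^{2\pi i\kappa_0}$ is transcendental, and embed $O[q^{\pm1}]$ in $\C$ by $q\mapsto q_0$. The order of vanishing at $\mathfrak m$ is a discrete valuation. Extend the associated absolute value to a non-archimedean absolute value $|\cdot|_{\mathfrak m}$ on $\C$.

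The space $M_\C=\C\otimes M$ and its exterior powers carry norms $\|\cdot\|$, given by the maximum of $|\cdot|_{\mathfrak m}$ on the coordinates in a basis of $M$. We have $\|\Pi_r^\pm\|\le1$, and we must prove equality. All limits and estimates below refer to the usual topology of $\C$.

For $n\in\Z$, write $\kappa=\kappa_0+n$, with $\arg\kappa\in\{0,\pi\}$. Fix a branch of $\log t$ on $\widetilde U$, and put
$$y_n(m)(t)=Y_\kappa(m)(\kappa t)\qquad(m\in\textstyle\bigwedge M_\C,\ t\in\widetilde U).$$
We say that $J\subset\{1,\dots,N\}$ is \emph{low} at $t$ if $\re\phi_i(t)\le\re\phi_j(t)$ for all $i\in J$ and $j\notin J$. It is \emph{strictly low} if these inequalities are strict.

\begin{lem}\label{bases}
For each $t\in\widetilde U$ there are bases $(m_j^+)$ and $(m_j^-)$ of $M_\C$ such that
$$y_n(m_j^\pm)(t)=e^{\kappa\phi_j(t)}(g_j(t)+o(1))\qquad\text{as }n\to\pm\infty.$$
If $J$ is low at $t$, then $m_J^+$ and $m^-_{J^c}$ do not depend on the choice of these bases. As functions of $t$, they are continuous on the set where $J$ is low, and locally constant on the set where $J$ is strictly low.
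\end{lem}

\begin{proof}
Let $G_n$ be the truncation of $G$ after the term in $\kappa^{-2}$, and put $\Psi_n=G_ne^{\kappa\phi}$. By \eqref{wkb},
\begin{equation}\label{residual}
\Psi_n'-\kappa\theta\Psi_n=\kappa^{-2}(g'_{1,2},\dots,g'_{N,2})\,e^{\kappa\phi}.
\end{equation}
The vector $y_{n+1}(m)(t)$ is obtained from $y_n(m)(t)$ in two steps. We first apply $P(\kappa,\kappa t)$, which gives $y_{n+1}(m)(t_1)$. We then transport from $t_1$ to $t$ by the equation $y'=(\kappa+1)\theta y$. This transport is bounded, since $t-t_1=O(1/n)$. Hence \eqref{formal} and \eqref{residual} show that $z_n=G_n^{-1}y_n(m)(t)$ satisfies
$$z_{n+1}=(e^{\phi(t)}+\Delta_n(t))z_n,$$
where $\Delta_n$ is holomorphic and locally uniformly $O(|n|^{-3})$. This is a summable perturbation of a constant invertible diagonal recursion. By the discrete Levinson theorem \cite{BL}, it has a fundamental matrix $(1+o(1))e^{\kappa\phi}$ as $n\to+\infty$, and another as $n\to-\infty$. This gives the two bases.

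Let $J$ be low, and pass to the exterior power of degree $|J|$. The entry $e^{\phi_J}$ then has minimal modulus on the diagonal, so no non-zero solution is $o(e^{\kappa\phi_J})$ as $n\to+\infty$. This proves that $m_J^+$ is unique. After division by $e^{\kappa\phi_J}$, the recursion has the form $x_{n+1}=(D+\Delta'_n)x_n$, where $De_J=e_J$ and the diagonal matrix $D^{-1}$ has entries of modulus at most $1$. The solution corresponding to $m_J^+$ is found, for large $n$, by iterating
$$x_n=e_J-\sum_{l\ge n}D^{n-l-1}\Delta'_lx_l.$$
The iteration converges locally uniformly on the set where $J$ is low, and gives $x_n=e_J+O(n^{-2})$. So $m_J^+(t)$ is continuous there, and holomorphic where $J$ is strictly low.

On the latter open set, apply $d/dt-\kappa\theta$ to the equality
$$y_n(m_J^+(t))(t)=\Psi_{n,J}(t)+e^{\kappa\phi_J(t)}O(n^{-2}).$$
By \eqref{residual} and Cauchy's estimates, we get $y_n(dm_J^+/dt)(t)=e^{\kappa\phi_J}O(1/n)$. Therefore $dm_J^+/dt=0$. The same argument, applied to the inverse recursion, deals with $m^-_{J^c}$.
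\end{proof}

For $J$ low at $t$, we define
$$h_J(t)=\log\|m_J^+\|+\log\|m^-_{J^c}\|.$$
By \eqref{det}, the wedge product of each of the two bases is $1$. So $h_J=0$ if $J$ or $J^c$ is empty.

The number $h_J(t)$ depends only on the image of $t$ in $U$ and on the set of eigenvalues indexed by $J$. Indeed, up to relabelling, a deck transformation multiplies each $g_j$ by a scalar and, by Lemma \ref{shift}, adds to each $\phi_j$ an element of $2\pi i\Z$. It thus multiplies $m_j^+$ and $m_j^-$ by the same scalar, and applies a power of the isometry $T$. The product of these $N$ scalars is $\pm1$ by \eqref{det}.

\subsection{The two ends}

\begin{lem}\label{atinfinity}
Suppose that $\re(a_it)<\re(a_jt)$ for all $i\in J$ and $j\notin J$. Then $h_J(\rho t)=0$ for all large real $\rho$.
\end{lem}

\begin{proof}
We work on the ray $\R_{>0}t$, far from the origin, in the exterior power of degree $|J|$, with $\kappa>0$. In the frame $(g_j)$, equation \eqref{scaled} is diagonal up to a term $O(t^{-2})$ which does not depend on $\kappa$. Also, $\re(\phi_I-\phi_J)$ increases along the ray whenever $|I|=|J|$ and $I\ne J$. By Gronwall's inequality, inward transport from $t'$ to $t$ has norm at most a constant times $|e^{\kappa(\phi_J(t)-\phi_J(t'))}|$, uniformly in $\kappa$.

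We have $g'_{j,2}=O(t^{-2})$ in \eqref{residual}. Variation of constants from $\infty$ therefore produces an exact solution
$$\Psi_{n,J}(t)+e^{\kappa\phi_J(t)}O(n^{-2}|t|^{-1}).$$
Let $(b_j)$ be the basis given by (ii) for $\vartheta=\arg t$. For fixed $n$, this solution differs from $y_n(b_J)$ by $o(e^{\kappa\phi_J})$ as $t\to\infty$. By the bound on transport, the two are equal. Letting $n\to+\infty$, we obtain $m_J^+=b_J$, so $\|m_J^+\|=1$. Taking $\kappa<0$ and $\vartheta=\arg t+\pi$ gives $\|m^-_{J^c}\|=1$ in the same way.
\end{proof}

As $t\to0$, each $t\phi_j'$ tends to an eigenvalue $c_j$ of $Z$, and
\begin{equation}\label{log}
\re\phi_j=c_j\log|t|+O(1).
\end{equation}
Let $r$ be an eigenvalue of $Z$ other than the smallest. Then $J_r=\{j\mid c_j\ge r\}$ is strictly low for small $t$.

\begin{lem}\label{atzero}
For small $t$, we have $h_{J_r}(t)=\log\|\Pi_r^+\|+\log\|\Pi_r^-\|$.
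\end{lem}

\begin{proof}
Write $J=J_r$, $d=|J|$ and $\Pi^\pm=\Pi_r^\pm$. The largest eigenvalue $C=\sum_{j\in J}c_j$ of $Z$ on $\bigwedge^d\C^N$ is simple, and so is the smallest eigenvalue $-C$ on $\bigwedge^{N-d}\C^N$. Choose corresponding eigenvectors $e^+$ and $e^-$ with $e^+\wedge e^-=1$.

\emph{Step 1: connection coefficients.} In this step, $\kappa$ is a complex variable. The two exterior powers of \eqref{ode} have Frobenius solutions $X_\kappa^\pm(s)=s^{\pm\kappa C}(e^\pm+O(s))$. Their Taylor coefficients are rational in $\kappa$, being obtained by inverting the matrices $l+\kappa(\pm C-Z)$ for $l\ge1$. So $X^+_\kappa$ has poles only at negative rational $\kappa$, and $X^-_\kappa$ only at positive rational $\kappa$. By (i), there are meromorphic functions $\beta^\pm$ such that
$$Y_\kappa(\Pi^\pm)=\beta^\pm(\kappa)X_\kappa^\pm.$$
The vectors $\Pi^\pm$ do not vanish at any $q\in\C^\times$. Hence the zeros and poles of $\beta^+$ are negative rationals, and those of $\beta^-$ are positive rationals. Put $D=\Pi^+\wedge\Pi^-\in O[q^{\pm1}]$. Taking Wronskians gives
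\begin{equation}\label{wronskian}
\beta^+(\kappa)\beta^-(\kappa)=D(e^{2\pi i\kappa}).
\end{equation}

Now compare the coefficients of $s^{(\kappa+1)C}$ in $(\bigwedge^dP)\,Y_\kappa(\Pi^+)=Y_{\kappa+1}(\Pi^+)$. As $P$ is polynomial in $\kappa$ and $1/s$, the ratio $\beta^+(\kappa+1)/\beta^+(\kappa)$ is rational. Therefore
\begin{equation}\label{ratio}
\beta^+(\kappa+1)/\beta^+(\kappa)=\rho_0\prod_l(\kappa+\nu_l)^{\epsilon_l},\qquad\rho_0\in\C^\times,\ \nu_l\in\Q,\ \epsilon_l=\pm1.
\end{equation}

\emph{Step 2: a unit.} Put $S(q)=\prod_l(1-qe^{2\pi i\nu_l})^{\epsilon_l}$. We claim that
\begin{equation}\label{unit}
|D(q_0)S(q_0)|_{\mathfrak m}=1.
\end{equation}
Let $\kappa_1\in\C$, and let $n$ be large. By \eqref{wronskian}, the order of $D$ at $e^{2\pi i\kappa_1}$ equals the order of $\beta^+$ at $\kappa_1-n$. Since $\beta^+$ has order $0$ at $\kappa_1+n$, equation \eqref{ratio} shows that this order is $-\sum\epsilon_l$, the sum being over the $l$ with $\kappa_1+\nu_l\in\Z$. So the rational function $DS$ has no zeros or poles on $\C^\times$, and it is a constant times a power of $q$.

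In the localisation of $O[q^{\pm1}]$ at the prime generated by $\mathfrak p$, the differences $q^c-q^{c'}$ with $c\neq c'$ are units. There $M$ is the direct sum of the eigenspaces of $T$, so $D$ is non-zero modulo $\mathfrak p$. Thus $D$ and $S$ both have Gauss norm $1$, and so does the constant. This proves \eqref{unit}.

\emph{Step 3: comparison with the asymptotic bases.} We return to $\kappa=\kappa_0+n$. The eigenvalue $t\phi'_J$ of $t\theta$ on $\bigwedge^d\C^N$ is simple and holomorphic near $t=0$. Thus $\phi_J=C\log t+C'+O(t)$ for a constant $C'$. Solving \eqref{wkb} for this eigenvalue, we find vectors $w_0,w_1$, holomorphic at $0$, such that $w_0(0)=e^+$, $w_1(0)=0$ and
$$(d/dt-\kappa\theta)\big(e^{\kappa\phi_J}(w_0+w_1/\kappa)\big)=\kappa^{-1}e^{\kappa\phi_J}w_1'.$$
Both $w_0$ and $g_J$ are eigenvectors whose derivatives have no component in their eigenline. So $g_J=\eta w_0$ for a constant $\eta$.

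Choose a holomorphic frame, orthonormal at $0$, adapted to this eigenline and to the sum of the other eigenspaces. Since $Z$ is Hermitian, the Hermitian part of $t\theta$ in this frame is at most $\re(t\phi_J')$ for small $t$. Hence, for $\kappa>0$, outward radial transport from $t'$ to $t$ is bounded by a constant times $|e^{\kappa(\phi_J(t)-\phi_J(t'))}|$. Variation of constants from $0$ gives an exact solution $e^{\kappa\phi_J}(w_0+O(|t|/n))$. By its behaviour at $0$, it equals $e^{\kappa C'}\kappa^{-\kappa C}X^+_\kappa(\kappa t)$. Putting $Q(\kappa)=\beta^+(\kappa)\kappa^{\kappa C}e^{-\kappa C'}$, we obtain
$$y_n(\Pi^+)(t)=\eta^{-1}Q(\kappa)\,e^{\kappa\phi_J}(g_J+o(1))\qquad(n\to+\infty).$$
The same argument for $J^c$ and $\kappa<0$, together with \eqref{det} and \eqref{wronskian}, gives
$$y_n(\Pi^-)(t)=\pm\eta\,D(q_0)Q(\kappa)^{-1}e^{\kappa\phi_{J^c}}(g_{J^c}+o(1))\qquad(n\to-\infty).$$

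Expand $\Pi^+$ in the basis $(m_I^+)_{|I|=d}$. If some $I\ne J$ occurred, the terms of largest growth would dominate, and the direction of $y_n(\Pi^+)(t)$ would not tend to that of $g_J$. The same applies to $\Pi^-$. So $Q$ has finite non-zero limits $Q_\pm$ as $n\to\pm\infty$, and
\begin{equation}\label{compare}
\Pi^+=\eta^{-1}Q_+\,m_J^+,\qquad\Pi^-=\pm\eta\,D(q_0)Q_-^{-1}\,m^-_{J^c}.
\end{equation}

\emph{Step 4: the ratio of the limits.} By \eqref{ratio}, on $\kappa_0+\Z$ the function $\beta^+$ is a constant times $\rho_0^n\prod_l\Gamma(\kappa+\nu_l)^{\epsilon_l}$. With our choice of $\arg\kappa$, Stirling's formula and the reflection formula give
$$\frac{\Gamma(\kappa+\nu)}{\sqrt{2\pi}\,\kappa^{\kappa+\nu-1/2}e^{-\kappa}}\longrightarrow
\begin{cases}1&(n\to+\infty),\\(1-q_0e^{2\pi i\nu})^{-1}&(n\to-\infty).\end{cases}$$
So there is a single function $c\,z^n\kappa^{a\kappa+b}$, with $a,b$ real, which is asymptotic to $Q(\kappa)$ as $n\to+\infty$ and to $S(q_0)Q(\kappa)$ as $n\to-\infty$. As $Q_+$ is finite and non-zero, we have $a=b=0$ and $z=1$. Hence $Q_+=S(q_0)Q_-$. The product of the two scalars in \eqref{compare} is therefore $\pm D(q_0)S(q_0)$, and \eqref{unit} completes the proof.
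\end{proof}

\subsection{Proof of Theorem \ref{integrality}}
For $t\in U$ and $\sigma\in\R$, the set $J(t,\sigma)=\{j\mid\re\phi_j(t)<\sigma\}$ is strictly low at $t$. We define a single-valued function on $U$ by
$$\delta(t)=\int_{-\infty}^\infty h_{J(t,\sigma)}(t)\,d\sigma.$$

Call the curves $\re\phi_i=\re\phi_j$, for $i\ne j$, \emph{walls}. Near any point of the Riemann sphere, $\phi_i-\phi_j$ is a non-constant convergent Puiseux series, with a simple pole in the case of $\infty$. The only exception is at $0$ when $c_i\ne c_j$, and then the corresponding wall avoids a neighbourhood of $0$. So the walls consist locally of finitely many arcs issuing from the point, and they cut $U$ into finitely many chambers. By Lemma \ref{bases}, the numbers $h_J(t)$ with $J$ strictly low take only finitely many values.

\emph{The function $\delta$ is subharmonic.} Fix $t_0\in U$ and bases $(m_j^\pm)$ at $t_0$. For \emph{every} subset $J$, put $f(J)=\log\|m_J^+\|+\log\|m^-_{J^c}\|$. For decomposable elements $x,y,z$ of $\bigwedge M_\C$, we have
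$$\|x\wedge y\wedge z\|\,\|x\|\le\|x\wedge y\|\,\|x\wedge z\|.$$
Indeed, this is the inequality $\|y\wedge z\|\le\|y\|\,\|z\|$ in the quotient by the subspace defined by $x$. Consequently $f$ is submodular, that is, $f(I\cup J)+f(I\cap J)\le f(I)+f(J)$. It vanishes on the empty set and on the full set. By Lov\'asz's theorem \cite{Lo}, the function
$$\hat f(x_1,\dots,x_N)=\int_{-\infty}^\infty f(\{j\mid x_j<\sigma\})\,d\sigma$$
is convex on $\R^N$.

Let $t$ be close to $t_0$, and let $J$ be strictly low at $t$. Then $J$ is strictly low on a local chamber whose closure contains both $t$ and $t_0$, so Lemma \ref{bases} gives $h_J(t)=f(J)$. Thus $\delta=\hat f(\re\phi_1,\dots,\re\phi_N)$ near $t_0$. A convex function of harmonic functions is subharmonic. Finally, $\delta$ is bounded near the finite set $\C^\times\setminus U$, so it extends to a subharmonic function on $\C^\times$.

\emph{The function $\delta$ is bounded near $\infty$.} For large $|t|$ we have $|\re\phi_j-\re(a_jt)|<1$. Suppose that $J=J(t,\sigma)$ for all $\sigma$ in an interval of length greater than $4$. Then $\re(a_jt)-\re(a_it)>2$ for $i\in J$ and $j\notin J$. So $J$ remains strictly low at $\rho t$ for all $\rho\ge1$, and $h_J(t)=0$ by Lemmas \ref{bases} and \ref{atinfinity}. The other subsets make a bounded contribution to $\delta(t)$.

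\emph{Conclusion.} By \eqref{log} and Lemma \ref{atzero}, as $t\to0$ we have
$$\delta(t)=\log(1/|t|)\sum_r(r-r')\big(\log\|\Pi_r^+\|+\log\|\Pi_r^-\|\big)+O(1),$$
where the sum is over the pairs $r'<r$ of consecutive eigenvalues of $Z$. Every $\log\|\Pi_r^\pm\|$ is at most $0$. Hence $\delta$ is a subharmonic function on $\C^\times$ which is bounded above, and so it is constant. The sum must then vanish, which forces $\|\Pi_r^\pm\|=1$ for all $r$. \qed

\section{Freeness of the cell ideals and cellularity}

We now return to Hecke algebras and prove the three theorems of the introduction.

\subsection{Proof of Theorem \ref{A}}
Let $\Pi\in\bigwedge\HH$ be the Pl\"ucker vector of $I_r$, scaled to have coprime coordinates in $R$. The submodule $I_r$ is locally a direct summand exactly where $\Pi$ does not vanish. By Proposition \ref{complex}, $\Pi$ does not vanish at any complex point. We will show that it does not vanish at any point $\bar{\mathbf u}$ with values in $\overline\F_p$. The modules $I_r$ and $\HH/I_r$ are then projective, and hence free by Swan's theorem \cite{Sw}.

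Let $O$ be the localisation of $\Z[e^{2\pi i/|W|}]$ at a prime $\mathfrak p$ above $p$, and fix a homomorphism $O\to\overline\F_p$. Every finitely generated subgroup of $\overline\F_p^\times$ is finite and cyclic. So we can write $\bar u_{H,j}=\zeta_H^j\bar q^{-k_{H,j}}$, with $\bar q\in\overline\F_p^\times$ and $k$ integral. We are free to change the $k_{H,j}$ by multiples of the order of $\bar q$. We may therefore arrange that:
\begin{itemize}
\item[(1)] the numbers $c_\chi(k)$ are ordered in the same way as the $c_\chi(\gamma)$;
\item[(2)] under $u_{H,j}\mapsto\zeta_H^jq^{-k_{H,j}}$, distinct monomials occurring in $\Pi$ acquire distinct degrees in $q$.
\end{itemize}
Indeed, these conditions hold on a non-empty open cone minus finitely many hyperplanes. Replacing $k$ by $|W|k$, and $\bar q$ by one of its $|W|$-th roots, we may also assume that $e_H$ divides $\sum_jk_{H,j}$ for all $H$.

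Let $M$ be the specialisation of $\HH$ to $O[q^{\pm1}]$ given in (2), and let $\Pi(q)$ be the image of $\Pi$. By (2), $\Pi(q)$ is non-zero modulo $\mathfrak p$. It has no zero in $\C^\times$ either, so its coordinates are coprime. By (1), it is the Pl\"ucker vector of the sum of the eigenspaces of $\boldsymbol\pi^{-1}$ for those eigenvalues $q^{c_\chi(k)}$ whose exponent exceeds a certain bound.

Multiplying the braided reflections by powers of $q$ identifies $M$ with the specialisation attached to a normalised integral parameter, and shifts all these exponents by the same integer. So we may assume that $k$ is normalised. By Proposition \ref{regular}, the hypotheses of Theorem \ref{integrality} are then satisfied by
$$\Lambda=\Lambda(x_0),\qquad Z=Z(k),\qquad T=\boldsymbol\pi^{-1},\qquad Y_\kappa(h)(s)=(hf_{\kappa k})(sx_0).$$
Here $\Lambda$ has trace zero because $V^W=0$, and $Z$ is Hermitian in the basis $W$ because $k$ is real. We conclude that $\Pi(\bar{\mathbf u})=\Pi(\bar q)\ne0$. \qed

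\subsection{Standard bases}\label{cellmodules}
From now on, we extend scalars to $\Rt$ without changing the notation. The following lemma will let us factor the layers of the chain of cell ideals.

\begin{lem}\label{flip}
Let $A$ be a regular noetherian domain, let $X$ and $Y$ be $n$-dimensional vector spaces over its fraction field, and let $L\subset X\otimes Y$ be a projective $A$-lattice. Suppose that $L\otimes L$ is stable under the map $\sigma_X$ which exchanges the two factors $X$ of $(X\otimes Y)^{\otimes2}$. Then $L=S\otimes_AS'$ for projective lattices $S\subset X$ and $S'\subset Y$.
\end{lem}

\begin{proof}
Define $\sigma_Y$ similarly. The product $\sigma_X\sigma_Y$ exchanges the two factors $L$, so $\sigma_Y$ also preserves $L\otimes L$. Regard $\sigma_X,\sigma_Y\in\End(L)\otimes\End(L)$ as maps $\End(L)^\vee\to\End(L)$. Over the fraction field, their images are $\End(X)$ and $\End(Y)$. Over any residue field, their images thus have dimension at most $n^2$. The products of elements of these two images span the whole endomorphism algebra, of dimension $n^4$, because the map attached to $\sigma_X\sigma_Y$ is bijective. So both maps have constant rank $n^2$.

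Their images are therefore direct summands, equal to the algebras $\mathcal E_X=\End(L)\cap\End(X)$ and $\mathcal E_Y=\End(L)\cap\End(Y)$. Moreover, $\mathcal E_X\otimes\mathcal E_Y\cong\End(L)$, so $\mathcal E_Y$ is an Azumaya algebra. The Brauer group of $A$ injects into that of its fraction field \cite[Theorem 7.2]{AG}. Hence $\mathcal E_Y=\End(S')$ for a projective lattice $S'\subset Y$, and Morita equivalence gives the result.
\end{proof}

By Theorem \ref{A}, the bimodule $L=I_r/I_{>r}$ is a projective $\Rt$-lattice in $\bigoplus_{c_\chi(\gamma)=r}V_\chi\otimes V_\chi^\vee$. We claim that $L$ is the direct sum of its intersections $L_\chi$ with these summands, and that each $L_\chi$ satisfies the hypothesis of Lemma \ref{flip}.

Both claims say that certain operators preserve a projective lattice, so they can be checked at the primes of height one. At the primes which contain no prime number, they follow from Proposition \ref{complex} by faithful flatness. Any other prime of height one lies over a prime number which is not bad. The localisation of $\HH$ at it is a separable order in a split algebra, hence a product of matrix algebras over a discrete valuation ring. Both claims are then clear.

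We obtain $L_\chi=S_\chi\otimes S'_\chi$, where $S_\chi$ is a left $\HH$-module, $S'_\chi$ is a right $\HH$-module, and both are projective over $\Rt$. By \cite{Sw}, a finitely generated projective module over a Laurent polynomial ring over a Dedekind ring is the sum of a free module and a module of rank one. The Picard group of $\Rt$ is that of its coefficient ring, and each of its elements becomes trivial in a finite extension of $K$. After enlarging $K$, we may thus choose bases $(x_a)$ of $S_\chi$ and $(y_b)$ of $S'_\chi$.

Let $C^\chi_{ab}\in I_r$ be any lift of $x_a\otimes y_b$. These elements form a basis of $\HH$ satisfying \eqref{standard}. This proves the first assertion of Theorem \ref{B}.

\subsection{The involution}\label{involution}
Call an antilinear involution $\iota$ of $V$ \emph{admissible} if it normalises $W$ and preserves each $W$-orbit in $\mathcal A$. Put $w^*=\iota w^{-1}\iota$ and $\chi^*(w)=\chi(w^*)$. We consider the condition
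\begin{equation}\label{count}
|\{w\in W\mid w^*=w\}|=\sum_{\chi\in\Irr(W)}\chi(1).
\end{equation}

We need two facts about irreducible groups. First, every group in Theorem \ref{C}(a) has an anti-involution $*$ satisfying \eqref{count}. For $G(de,e,n)$ with $\gcd(e,n)\le2$, one can take transposition \cite{Ca}; for the exceptional groups, see \cite{Mar}. By the twisted Frobenius--Schur theorem \cite{KM}, condition \eqref{count} implies that $*$ preserves every conjugacy class, and that $w\mapsto(w^*)^{-1}$ is complex conjugation of matrices in a suitable basis of $V$. So $*$ comes from an admissible $\iota$.

Second, the remaining groups also have an admissible $\iota$. For $G(de,e,n)$, we conjugate the coordinates. The groups $G_{27}$, $G_{29}$ and $G_{34}$ have a single orbit of hyperplanes, and have matrix models stable under complex conjugation \cite{MM}. For a reducible group, we take direct sums.

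\begin{proof}[End of the proof of Theorem \ref{B}]
Let $\iota$ be admissible, and move the base point to a point of $\mathcal M$ fixed by $\iota$. As $\iota$ reverses the orientation of the normal line to a hyperplane, the anti-involution $b\mapsto\iota(b)^{-1}$ of $B(W)$ takes braided reflections around $H$ to braided reflections around $\iota(H)$. It therefore induces a linear anti-involution $*$ of $\HH$, which specialises to $w\mapsto w^*$. We have $c_{\chi^*}=c_\chi$. So $*$ preserves the cell ideals and maps $L_\chi$ to $L_{\chi^*}$.

If $\chi^*\ne\chi$, we choose the basis for one of the two characters, and define the other by $C^{\chi^*}_{ba}=(C^\chi_{ab})^*$.

If $\chi^*=\chi$, then over the fraction field $*$ is an involution of the matrix algebra $S_\chi\otimes S'_\chi$. It thus has the form
$$x\otimes\alpha(x')\longmapsto\epsilon_\chi\,x'\otimes\alpha(x),$$
with $\epsilon_\chi=\pm1$ and $\alpha$ an isomorphism from $S_\chi$ to $S'_\chi$ over that field. After enlarging $K$, we can scale $\alpha$ so that its entries lie in $\Rt$ and are not all contained in a prime of height one. As $*$ preserves $L_\chi$, the product of any entry of $\alpha$ with any entry of $\alpha^{-1}$ lies in $\Rt$. Hence $\alpha$ is invertible over $\Rt$. Taking $y_b=\alpha(x_b)$, we obtain $(C^\chi_{ab})^*\equiv\epsilon_\chi C^\chi_{ba}$.
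\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(a)]
In the basis just constructed, the trace of $*$ on $\HH$ is $\sum_{\chi^*=\chi}\epsilon_\chi\chi(1)$. Specialising to the group algebra shows that this trace equals the left-hand side of \eqref{count}. So \eqref{count} forces $\chi^*=\chi$ and $\epsilon_\chi=1$ for all $\chi$.

It remains to choose the lifts so that $(C^\chi_{ab})^*=C^\chi_{ba}$ holds exactly. Suppose that this has been done in $I_{>r}$, and let $c_\chi(\gamma)=r$. For $a<b$, choose $C^\chi_{ab}$ freely and put $C^\chi_{ba}=(C^\chi_{ab})^*$. Now let $C$ be a lift of $x_a\otimes y_a$. The element $z=C^*-C$ lies in $I_{>r}$ and satisfies $z^*=-z$. Since $*$ permutes a basis of $I_{>r}$ and $2$ is not a zero divisor, we have $z=y-y^*$ for some $y\in I_{>r}$. Then $C^\chi_{aa}=C+y$ is fixed by $*$.
\end{proof}

\subsection{Hecke algebras which are not cellular}
We finish by proving Theorem \ref{C}(b). Let $W=G(e,e,3)$ with $3\mid e$. By \cite{CP}, the group $B(W)$ is generated by braided reflections $s$ and $t_i$, for $i\in\Z/e\Z$, with defining relations
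$$st_is=t_ist_i,\qquad t_{i+1}t_i=t_{j+1}t_j.$$
The braid group of $\mathfrak S_3$ is generated by $\sigma_i$, for $i\in\Z/3\Z$, with relations $\sigma_{i+1}\sigma_i=\sigma_{j+1}\sigma_j$. Any two of the $\sigma_i$ satisfy the braid relation of length $3$. We thus have four surjections $\HH(W)\to\HH(\mathfrak S_3)$, namely
$$f_\infty:\ t_i\mapsto\sigma_0,\ s\mapsto\sigma_1,\qquad\qquad f_l:\ t_i\mapsto\sigma_i,\ s\mapsto\sigma_l\quad(l\in\Z/3\Z).$$

Suppose that $\HH$ is cellular, with involution $*$. Over the fraction field, the algebra is semisimple and its simple modules are self-dual \cite{GL}, so $*$ preserves every two-sided ideal. Hence $*$ preserves every saturated ideal of $\HH$. In particular, it preserves the kernels of the four surjections and fixes the two linear characters.

Let $\omega$ be a primitive cube root of unity, and specialise $\Rt$ to $\C$ so that the two parameters become $\omega$ and $-1$. Let $(\alpha,\beta)$ be $(\omega,-1)$ or $(-1,\omega)$. We compute the space $E(\alpha,\beta)$ of extensions between the two linear characters, by sending each generator $g$ to the matrix $\left(\begin{smallmatrix}\alpha&x_g\\0&\beta\end{smallmatrix}\right)$.

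The relation $st_is=t_ist_i$ reads $(\alpha^2-\alpha\beta+\beta^2)(x_s-x_{t_i})=0$, which always holds. The other relations say that $\alpha x_{t_i}+\beta x_{t_{i+1}}$ does not depend on $i$. With $\eta=-\alpha/\beta$, the solutions are
$$x_{t_i}=x+\eta^iy,\qquad x_s=x+z\qquad(x,y,z\in\C).$$
The split extensions are those with $y=z=0$, so $E(\alpha,\beta)$ is a plane with coordinates $(y,z)$. The extensions which factor through $f_\infty$ form the line $y=0$. Those which factor through $f_l$ form the line $z=\eta^ly$.

Duality with respect to $*$ is a linear isomorphism $E(\omega,-1)\to E(-1,\omega)$ which matches the lines attached to each of the four surjections. We have $\eta=\omega$ on the first plane and $\eta=\omega^{-1}$ on the second. In the coordinate $z/y$, we therefore obtain an affine transformation of $\C$ which sends $\omega^l$ to $\omega^{-l}$ for all $l$. It fixes $1$ and the barycentre $0$, so it is the identity. This is a contradiction. \qed

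\begin{thebibliography}{CCPP}

\bibitem[AG]{AG} M.~Auslander, O.~Goldman, \emph{The Brauer group of a commutative ring}, Trans. Amer. Math. Soc. 97 (1960).

\bibitem[BT]{BT} G.~Bellamy, U.~Thiel, \emph{Cellularity of endomorphism algebras of tilting objects}, Adv. Math. 404 (2022).

\bibitem[BL]{BL} Z.~Benzaid, D.~A.~Lutz, \emph{Asymptotic representation of solutions of perturbed systems of linear difference equations}, Stud. Appl. Math. 77 (1987).

\bibitem[BC]{BC} Yu.~Berest, O.~Chalykh, \emph{Quasi-invariants of complex reflection groups}, Compos. Math. 147 (2011).

\bibitem[BMM]{BMM} M.~Brou\'e, G.~Malle, J.~Michel, \emph{Towards Spetses I}, Transform. Groups 4 (1999).

\bibitem[BMR]{BMR} M.~Brou\'e, G.~Malle, R.~Rouquier, \emph{Complex reflection groups, braid groups, Hecke algebras}, J. Reine Angew. Math. 500 (1998).

\bibitem[Ca]{Ca} F.~Caselli, \emph{Involutory reflection groups and their models}, J. Algebra 324 (2010).

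\bibitem[CC]{CC} E.~Chavli, M.~Chlouveraki, \emph{The freeness and trace conjectures for parabolic Hecke subalgebras}, arXiv preprint (2020).

\bibitem[CCPP]{CCPP} E.~Chavli, M.~Chlouveraki, G.~Pfeiffer, K.~Psaromiligkos, \emph{The BMM symmetrising trace conjecture holds for all complex reflection groups}, arXiv:2611.21912.

\bibitem[CGG]{CGG} M.~Chlouveraki, I.~Gordon, S.~Griffeth, \emph{Cell modules and canonical basic sets for Hecke algebras from Cherednik algebras}, arXiv:1104.4070.

\bibitem[CL]{CL} E.~A.~Coddington, N.~Levinson, \emph{Theory of ordinary differential equations}, McGraw-Hill, 1955.

\bibitem[CP]{CP} R.~Corran, M.~Picantin, \emph{A new Garside structure for the braid groups of type $(e,e,r)$}, J. Lond. Math. Soc. 84 (2011).

\bibitem[DR]{DR} J.~Du, H.~Rui, \emph{Based algebras and standard bases for quasi-hereditary algebras}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[EV]{EV} P.~Etingof, A.~Varchenko, \emph{Periodic and quasi-motivic pencils of flat connections}, arXiv:2401.00636.

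\bibitem[GMN]{GMN} D.~Gaiotto, G.~Moore, A.~Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).

\bibitem[Ge1]{Ge07} M.~Geck, \emph{Hecke algebras of finite type are cellular}, Invent. Math. 169 (2007).

\bibitem[Ge2]{Ge09} M.~Geck, \emph{Leading coefficients and cellular bases of Hecke algebras}, Proc. Edinb. Math. Soc. 52 (2009).

\bibitem[GGOR]{GGOR} V.~Ginzburg, N.~Guay, E.~Opdam, R.~Rouquier, \emph{On the category $\mathcal O$ for rational Cherednik algebras}, Invent. Math. 154 (2003).

\bibitem[GL]{GL} J.~J.~Graham, G.~I.~Lehrer, \emph{Cellular algebras}, Invent. Math. 123 (1996).

\bibitem[HMR]{HMR} J.~Hu, A.~Mathas, S.~Rostam, \emph{Skew cellularity of the Hecke algebras of type $G(\ell,p,n)$}, Represent. Theory 27 (2023).

\bibitem[KM]{KM} N.~Kawanaka, H.~Matsuyama, \emph{A twisted version of the Frobenius--Schur indicator and multiplicity-free permutation representations}, Hokkaido Math. J. 19 (1990).

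\bibitem[Lo]{Lo} L.~Lov\'asz, \emph{Submodular functions and convexity}, in: Mathematical programming: the state of the art, Springer, 1983.

\bibitem[Mal]{Mal} G.~Malle, \emph{On the rationality and fake degrees of characters of cyclotomic algebras}, J. Math. Sci. Univ. Tokyo 6 (1999).

\bibitem[Mar]{Mar} E.~Marberg, \emph{Automorphisms and generalized involution models of finite complex reflection groups}, J. Algebra 334 (2011).

\bibitem[MM]{MM} I.~Marin, J.~Michel, \emph{Automorphisms of complex reflection groups}, Represent. Theory 14 (2010).

\bibitem[RJ]{RdJ} M.~R\"osler, M.~de Jeu, \emph{Asymptotic analysis for the Dunkl kernel}, J. Approx. Theory 119 (2002).

\bibitem[Sw]{Sw} R.~G.~Swan, \emph{Projective modules over Laurent polynomial rings}, Trans. Amer. Math. Soc. 237 (1978).

\end{thebibliography}
\end{document}
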